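\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\allowdisplaybreaks

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cR}{\mathcal R}
\newcommand{\fL}{\mathfrak L}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Derivations of rational VOAs]{Derivations of rational vertex operator algebras via $\phi$-coordinated modules}
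\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove that every derivation of a rational, $C_2$-cofinite vertex operator algebra $V$ of CFT type is the zero mode of a unique vector of weight one. This confirms a conjecture of Dong and Griess for $C_2$-cofinite algebras. It follows that the outer automorphism group of $V$ is finite, and that $\Aut(V)$ is finite exactly when $V_1=0$. The proof rests on a deformation of the Lie algebra attached to $\phi_1$-coordinated modules.
\end{abstract}

\maketitle

\section{Introduction}

Vertex operator algebras are algebraic models of chiral conformal field theories, and their symmetry groups range from complex simple Lie groups to the Monster. The basic source of continuous symmetry is the weight one subspace. If $V=\bigoplus_{n\ge0}V_n$ and $V_0=\C\one$, then $V_1$ is a Lie algebra and the zero mode $J_{(0)}$ of each $J\in V_1$ is a derivation of $V$. Such derivations are called inner. Dong and Griess \cite{DG} proved that the automorphism group of a finitely generated vertex operator algebra is a linear algebraic group. The conjecture that a rational vertex operator algebra has only inner derivations goes back to their paper. It is an algebraic form of Noether's theorem, and its best known special case predicts that $\Aut(V)$ is finite when $V_1=0$.

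These statements have been verified for a number of families by using their particular structure. Examples are the lattice algebras \cite{DN}, the rational affine and Virasoro algebras (see \cite{Q}), the framed algebras with $V_1=0$ \cite{M}, and the holomorphic algebras of central charge $24$ with $V_1\ne0$ \cite{BLS}. We know of no earlier general argument, even for holomorphic algebras with $V_1=0$.

In this paper we show that
\[
V_1\longrightarrow \Der(V),\qquad J\mapsto J_{(0)}
\]
is an isomorphism for every rational, $C_2$-cofinite vertex operator algebra of CFT type. Neither unitarity nor self-duality is assumed.

The method uses the theory of $\phi$-coordinated modules \cite{Li3,BLP}, and one step parallels a construction used by Chen, Li and Yu \cite{CLY} for toroidal Lie algebras. There one keeps a vertex algebra fixed and replaces the derivation $\frac{d}{dz}$ of the ring of coefficients by $z^\epsilon\frac d{dz}$. This produces a deformed Lie algebra whose modules are still governed by the original vertex algebra. We start from $\epsilon=1$ and deform once more, by the derivation $D$ of $V$ that we wish to study:
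\begin{equation}\label{intro}
z\frac{d}{dz}\ \rightsquigarrow\ z\frac d{dz}+\delta D,\qquad \delta^2=0.
\end{equation}
We prove that $D$ is inner as soon as the vacuum expectation value survives this deformation. To see that it does survive, we change the ring of coefficients to the ring of elliptic functions.

The paper is arranged as follows. In Section 2 we recall what is needed about rational vertex operator algebras, introduce the Lie algebra attached to \eqref{intro}, and compute its relations (Proposition \ref{prp:rel}). In Section 3 we state the first main result, Theorem \ref{main}. From it we deduce the second, Theorem \ref{main2}, which describes the automorphism group.

Sections 4 and 5 contain the proof of Theorem \ref{main}. In Section 4 we study matrix coefficients and traces on $\phi_1$-coordinated modules. The main point is a formula for traces with $D$ inserted (Proposition \ref{prp:trace}). In Section 5 this formula shows that an expression of the form
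\[
\alpha+\tfrac1{12}E_2\,\beta
\]
vanishes, where $\alpha$ and $\beta$ are defined over $\C(E_4,E_6)$ and $\beta$ is the obstruction to the deformation. The Eisenstein series $E_2$ does not lie in that field, so $\beta=0$. Applying $L(-1)$ to the deformed vacuum then yields the vector $J$.

Several further ideas are borrowed. The trace calculus and the finiteness argument in Section 4.2 are Zhu's \cite{Zh}. The relations on which $\beta$ is evaluated are cycles for the first chiral homology of an elliptic curve, studied by van Ekeren and Heluani \cite{EH}. Dong and Mason \cite{DM} used the failure of modularity of $E_2$ to prove that $V_1$ is reductive. Proposition \ref{prp:PW} is a small case of the Peter--Weyl theorems of \cite{Li2,DJ}, and the functional in Lemma \ref{lem:inner} is the first order term of Li's $\Delta$-operator \cite{Li1}.

All vector spaces are over $\C$, and $\N$ is the set of nonnegative integers. We use three variables, related by
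\[
z=e^x,\qquad y=z-1,
\]
so that $\C((y))=\C((x))$. We write $g'$ and $g^{(k)}$ for derivatives with respect to $\frac d{dx}=z\frac d{dz}$. The letter $q$ is a further independent variable.

\section{Derivations of vertex operator algebras}
This section fixes the setting and attaches a Lie algebra to each derivation.

\subsection{Rational vertex operator algebras}
Let $(V,Y,\one,\omega)$ be a vertex operator algebra \cite{LL} of \emph{CFT type}, that is, $V=\bigoplus_{n\ge 0}V_n$ and $V_0=\C\one$. On $V$ and on its modules we write
\[
Y(a,y)=\sum_{n\in\Z}a_{(n)}y^{-n-1},\qquad a_n=a_{(n+\wt a-1)},\qquad L(n)=\omega_n .
\]
The second notation is defined for homogeneous $a$ and extended linearly. One calls $V$ \emph{rational} if every admissible $V$-module is completely reducible. It is \emph{$C_2$-cofinite} if the span $C_2(V)$ of the vectors $a_{(-2)}b$ has finite codimension.

From now on $V$ is rational and of CFT type. Then $V$ is simple, since it is a direct sum of irreducible submodules and one of them contains $V_0$. By \cite{DLM2} there are finitely many irreducible admissible modules $M^1=V,M^2,\dots,M^s$. Each is a sum $M^j=\bigoplus_{m\in\N}M^j(m)$ of finite-dimensional $L(0)$-eigenspaces, with $M^j(0)\neq0$ and $a_nM^j(m)\subset M^j(m-n)$.

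The next result is due to Zhu \cite{Zh} for $n=0$ and to Dong, Li and Mason \cite{DLM3} in general (see also \cite{DJ}). We need it for $n=0,1$.

\begin{thm}\label{thm:An}
For $n\in\N$, let $O_n(V)$ be spanned by the vectors
\[
(L(-1)+L(0))a,\qquad \Res_y\frac{(1+y)^{\wt a+n}}{y^{2n+2}}Y(a,y)b
\]
with $a,b\in V$ homogeneous. Then $b\mapsto b_0$ induces a linear isomorphism
\[
V/O_n(V)\longrightarrow\bigoplus_{j=1}^s\bigoplus_{m=0}^n\End M^j(m).
\]
\end{thm}

A \emph{derivation} of $V$ is a linear map $D:V\to V$ such that $D\omega=0$ and
\[
D(a_{(n)}b)=(Da)_{(n)}b+a_{(n)}Db\qquad(a,b\in V,\ n\in\Z).
\]
It kills $\one$ and commutes with all $L(n)$, so it preserves the grading. The derivations form a Lie algebra $\Der(V)$. For $J\in V_1$, skew symmetry gives $J_{(0)}\omega=-\frac12L(-1)^2L(1)J=0$. Hence $J\mapsto J_{(0)}$ is a Lie algebra homomorphism $V_1\to\Der(V)$.

Put $\DD=\C[\delta]/(\delta^2)$.

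\begin{lem}\label{lem:lift}
Let $D\in\Der(V)$. On each $M^j$ there is a grading-preserving operator $D_j$ with $[D_j,a_n]=(Da)_n$ for all $a\in V$ and $n\in\Z$.
\end{lem}

\begin{proof}
The operators $Y(a,y)+\delta Y(Da,y)$ make $M^j\ot\DD$ a $V$-module. By rationality its projection onto $M^j$ has a section, which we write as $w\mapsto w+\delta D_jw$. The section is a module map, and this is the required identity. Taking $a=\omega$ shows that $D_j$ commutes with $L(0)$.
\end{proof}

\subsection{The Lie algebra $\fL(V,D)$}
Following \cite{Zh}, set
\[
Y[a,x]=Y(e^{xL(0)}a,e^x-1)=\sum_{n\in\Z}a_{[n]}x^{-n-1}.
\]
Then $(V,Y[\cdot,x],\one)$ is a vertex algebra with translation operator $\p=L(-1)+L(0)$. For $a\in V$ and $g\in\C((x))$ define an operator on $V$ by
\begin{equation}\label{eq:ag}
a[g]=\Res_x g\,Y[a,x]=\Res_y g\,z^{\wt a-1}Y(a,y),
\end{equation}
where the second expression is for homogeneous $a$. The vertex algebra axioms give
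\begin{gather}
[a[g],b[h]]=\sum_{k\ge0}\frac1{k!}(a_{[k]}b)[g^{(k)}h],\label{eq:comm}\\
[\p,a[g]]=(\p a)[g]=-a[g'],\qquad a[g]\one=\Res_x g\,e^{x\p}a.\label{eq:trans}
\end{gather}

Let $\cR=\C[z^{\pm1},(z-1)^{-1}]\subset\C((x))$. For $k,l\in\Z$, let $\cR_{k,l}$ consist of the functions in $\cR$ of order at least $k$ at $z=0$ and at least $l$ at $z=\infty$. Negative orders allow poles. The vector field $z\frac d{dz}$ vanishes at both points, so
\begin{equation}\label{eq:filt}
(\cR_{k,l})'\subset\cR_{k,l},\qquad \cR_{k,l}\cR_{k',l'}\subset\cR_{k+k',l+l'}.
\end{equation}
Set
\[
\rho=\frac{z}{(z-1)^2}=x^{-2}-\frac1{12}+\cdots .
\]
The functions $\rho,\rho',\rho'',\dots$ have poles of orders $2,3,4,\dots$ at $z=1$. They form a basis of $\cR_{1,1}$, because an element of $\cR_{1,1}$ with at most a simple pole at $z=1$ is zero. By \eqref{eq:ag} and \eqref{eq:trans},
\begin{equation}\label{eq:On}
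\p a=a[\rho]\one,\qquad O_n(V)=\p V+\mathrm{Span}\{a[\rho^{\,n+1}]b\mid a,b\in V\}.
\end{equation}

Now fix $D\in\Der(V)$. For $a\in V$ and $g\in\cR$ define an operator on $V\ot\DD$ by
\[
a\{g\}=a[g]+\delta\,(Da)[xg].
\]
Let $\fL(V,D)$ be the $\DD$-span of these operators, and let $\fL_{k,l}$ be the $\DD$-span of those with $g\in\cR_{k,l}$. The following relations show that $\fL(V,D)$ is a Lie algebra. For $\delta=0$ they are the relations of the $\epsilon$-deformation in \cite[Section 4.2]{CLY} with $\epsilon=1$, taken over the ring $\cR$.

\begin{prp}\label{prp:rel}
For $a,b\in V$ and $g,h\in\cR$ the following hold.
\begin{enumerate}
\item $(\p a)\{g\}+a\{g'\}+\delta\,(Da)\{g\}=0$.
\item $\displaystyle[a\{g\},b\{h\}]=\sum_{k\ge0}\frac1{k!}(a_{[k]}b)\{g^{(k)}h\}+\delta\sum_{k\ge0}\frac1{k!}\big((Da)_{[k+1]}b\big)\{g^{(k)}h\}$.
\item $[\fL_{k,l},\fL_{k',l'}]\subset\fL_{k+k',l+l'}$, and $L(-1)\in\fL_{-1,1}$.
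\end{enumerate}
\end{prp}

\begin{proof}
The map $D$ commutes with $\p$ and is a derivation of every product $a_{[k]}b$. Thus (1) follows from \eqref{eq:trans}. In (2) the terms without $\delta$ agree by \eqref{eq:comm}. Since $(xg)^{(k)}=xg^{(k)}+kg^{(k-1)}$, the coefficient of $\delta$ on the left is
\[
[(Da)[xg],b[h]]+[a[g],(Db)[xh]]
=\sum_{k\ge0}\frac{\big(D(a_{[k]}b)\big)[xg^{(k)}h]}{k!}+\sum_{k\ge1}\frac{\big((Da)_{[k]}b\big)[g^{(k-1)}h]}{(k-1)!}.
\]
This is the coefficient of $\delta$ on the right. The first part of (3) follows from (2) and \eqref{eq:filt}. Finally $L(-1)=\omega[z^{-1}]=\omega\{z^{-1}\}$, because $D\omega=0$.
\end{proof}

\section{Automorphism groups of rational vertex operator algebras}
Here we state the two main results and derive the second from the first.

\subsection{The derivation algebra}
Our first main result is the following. Its proof occupies Sections 4 and 5.

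\begin{thm}\label{main}
Let $V$ be a rational, $C_2$-cofinite vertex operator algebra of CFT type. Then $J\mapsto J_{(0)}$ is an isomorphism of Lie algebras from $V_1$ onto $\Der(V)$.
\end{thm}

\begin{rem}
Rationality cannot be dropped. For $p\ge2$ the triplet algebra $\mathcal W(p)$ is $C_2$-cofinite of CFT type and has no vectors of weight one \cite{AM}. Its automorphism group is $\mathrm{PSL}_2(\C)$ \cite{ALM}. Cofiniteness enters our proof only through Proposition \ref{prp:free}. We do not settle the conjecture for rational algebras that are not assumed to be $C_2$-cofinite.
\end{rem}

\subsection{The automorphism group}
Let $\Inn(V)$ be the subgroup of $\Aut(V)$ generated by the automorphisms $\exp(J_{(0)})$ with $J\in V_1$. Our second main result identifies this subgroup.

\begin{thm}\label{main2}
Let $V$ be as in Theorem \ref{main}.
\begin{enumerate}
\item The identity component of $\Aut(V)$ is $\Inn(V)$, and its Lie algebra is $V_1$. In particular $\Aut(V)/\Inn(V)$ is finite.
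\item $\Aut(V)$ is finite if and only if $V_1=0$.
\item If $V$ is self-dual, then $\Aut(V)$ is reductive.
\end{enumerate}
\end{thm}

\begin{proof}
A graded complement of $C_2(V)$ generates $V$, so $V$ is finitely generated. By \cite{DG}, $\Aut(V)$ is then a linear algebraic group. It acts rationally on each $V_n$ and faithfully on a finite sum of them. Its Lie algebra acts faithfully on $V$ by derivations, and it contains every $J_{(0)}$ because $\exp(tJ_{(0)})$ is a one-parameter subgroup. By Theorem \ref{main} this Lie algebra is $V_1$. A connected complex Lie group is generated by exponentials, and an algebraic group has finitely many components. This proves (1) and (2).

If $V$ is self-dual, then $V$ is a completely reducible $V_1$-module by the theorem of Dong and Mason \cite{DM}. So the identity component has a faithful, completely reducible, finite-dimensional representation. Hence it is reductive.
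\end{proof}

\begin{rem}
Part (2) applies to every holomorphic, $C_2$-cofinite vertex operator algebra of CFT type with $V_1=0$, in any central charge. In central charge $24$ such an algebra is conjectured to be the moonshine module. The finiteness of its automorphism group is thus independent of that conjecture.
\end{rem}

\section{Matrix coefficients and traces on $\phi_1$-coordinated modules}
This section prepares the two tools used in the proof of Theorem \ref{main}.

\subsection{Matrix coefficients}
Let $M$ be one of the modules $M^j$. The fields
\[
Y(z^{L(0)}a,z)=\sum_{n\in\Z}a_nz^{-n}
\]
make $M$ a $\phi_1$-coordinated module for $(V,Y[\cdot,x],\one)$, where $\phi_1(z,x)=ze^x$ \cite{Li3}. We use the Jacobi-type identity for such modules (see \cite{BLP,CLY}) in the form below. For $g\in\cR$, let $g^\infty=\sum_n g_n^\infty z^n$ and $g^0=\sum_n g_n^0z^n$ be its expansions in $\C((z^{-1}))$ and in $\C((z))$.

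\begin{lem}\label{lem:jac}
For $a,b\in V$, $g\in\cR$ and $m\in\Z$, we have on $M$
\[
(a[g]b)_m=\sum_{n\in\Z}\big(g^\infty_n\,a_nb_{m-n}-g^0_n\,b_{m-n}a_n\big).
\]
\end{lem}

\begin{proof}
We may assume that $a,b$ are homogeneous and that $g=z^p(z-1)^r$. Put $k=p+\wt a-1$ and $l=m-p-r+\wt b-1$. By \eqref{eq:ag} the assertion reads
\[
\sum_{i\ge0}\binom ki(a_{(r+i)}b)_{(k+l-i)}
=\sum_{i\ge0}(-1)^i\binom ri\big(a_{(k+r-i)}b_{(l+i)}-(-1)^rb_{(l+r-i)}a_{(k+i)}\big).
\]
This is the component form of the Jacobi identity for $M$.
\end{proof}

Define the \emph{vacuum functional} $\chi\in V^*$ by $b_0\one=\chi(b)\one$. Thus $\chi(\one)=1$ and $\chi(V_n)=0$ for $n>0$. In particular $\chi\circ L(-1)=0$. Lemma \ref{lem:jac} gives
\begin{equation}\label{eq:chi}
\chi\circ a[g]=0\qquad(a\in V,\ g\in\cR_{1,1}).
\end{equation}
Set $\gamma=z^2/(z-1)^2\in\cR_{2,0}$. The same lemma gives
\begin{equation}\label{eq:gamma}
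(a[\gamma]b)_mw=a_0b_mw\qquad(w\in M(m),\ m=0,1).
\end{equation}
Using Theorem \ref{thm:An}, fix $e\in V$ such that $e_0$ is the identity on $V_0$ and is zero on $M^j(0)$ for $j\ne1$. By \eqref{eq:gamma} we have $\chi\circ e[\gamma]=\chi$.

\begin{prp}\label{prp:PW}
Assume that there is $u\in V_1$ with $u_{(0)}u=0$ and $u_{(1)}u=\one$. Let $\eta\in V^*$ satisfy
\[
\eta\circ(\p+1)=0,\qquad \eta\circ a[g]=0\quad(a\in V,\ g\in\cR_{2,1}).
\]
Then there is $J\in V_1$ such that $\eta(e[\gamma]b)=-\chi(b_1J)$ for all $b\in V$.
\end{prp}

\begin{proof}
Put
\[
f=z-\rho=\frac{z^2(z-2)}{(z-1)^2}\in\cR_{2,-1},\qquad h=\frac{z^2}{(z-1)^3}\in\cR_{2,1},\qquad \theta=\eta\circ u[f].
\]
By \eqref{eq:comm} and \eqref{eq:filt}, $[u[f],a[\rho^2]]$ is a sum of operators $c[g]$ with $g\in\cR_{4,1}$. Hence $\theta\circ a[\rho^2]=0$. Next, $f'-f=\rho-\rho'$ lies in $\cR_{2,-1}\cap\cR_{1,1}=\cR_{2,1}$, so \eqref{eq:trans} gives
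\[
\theta\circ\p=\eta\circ\p\circ u[f]+\eta\circ u[f']=\eta\circ u[f'-f]=0.
\]
By \eqref{eq:On}, $\theta$ vanishes on $O_1(V)$. Theorem \ref{thm:An} now shows that $\theta$ is a finite sum of functionals $b\mapsto\langle w',b_0w\rangle$, with $w\in M^j(m)$, $w'\in M^j(m)^*$ and $m\le1$.

We have $u_{[1]}u=\one$, and $u_{[k]}u=0$ for all other $k\ge0$. So $[u[f],u[h]]$ is the scalar $\Res_{z=1}h\,df$. The form $h\,df$ is regular at $0$ and has residue $-1$ at $\infty$, so this scalar is $1$. As $\eta\circ u[h]=0$, we obtain $\eta=\theta\circ u[h]$.

For $w$ as above, Lemma \ref{lem:jac} gives $(u[h]b)_0w=u_{-1}b_1w$. Therefore $\eta$ is a finite sum of functionals
\[
b\mapsto\langle w'',b_1w\rangle,\qquad w\in M^j(1),\quad w''\in M^j(0)^*.
\]
By \eqref{eq:gamma}, composition with $e[\gamma]$ kills the terms with $j\ne1$ and fixes those with $j=1$. The latter add up to $b\mapsto-\chi(b_1J)$ for some $J\in V_1$.
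\end{proof}

\subsection{Traces and elliptic functions}
Let $S=\C[[q]]$. For $k\ge1$ let
\[
E_{2k}=1-\frac{4k}{B_{2k}}\sum_{n\ge1}\frac{n^{2k-1}q^n}{1-q^n}\in S
\]
be the Eisenstein series, where $B_{2k}$ is the Bernoulli number. Put $R=\C[E_4,E_6]\subset S$. We use two classical facts (see \cite{Za}): $E_{2k}\in R$ for $k\ge2$, and $E_2,E_4,E_6$ are algebraically independent over $\C$.

Consider
\[
P=\frac{z+1}{2(z-1)}-\sum_{n\ge1}\frac{q^n(z^n-z^{-n})}{1-q^n}
=\frac1x+\sum_{k\ge1}\frac{B_{2k}}{(2k)!}E_{2k}x^{2k-1}.
\]
The second expression shows that
\begin{equation}\label{eq:Pzeta}
P=\zeta+\tfrac1{12}E_2\,x\qquad\text{with }\zeta\in R((x)).
\end{equation}
Set $p_0=1$ and $p_k=\zeta^{(k)}$ for $k\ge1$. Since $p_1=-\rho-\frac1{12}$ at $q=0$, the specializations of the $p_k$ at $q=0$ span $\C\oplus\cR_{1,1}$.

Let $\mathcal A\subset\cR[[q]]$ be the $S$-algebra generated by $P$ and its derivatives. It contains every $p_k$. Each $g\in\mathcal A$ lies in $S((x))$, so $a[g]b\in V\ot S$ is defined. We form $g^\infty$ and $g^0$ coefficientwise in $q$. For $P$ this gives
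\[
P^\infty=\frac12+\sum_{n\ne0}\frac{q^nz^n}{q^n-1}\in\C[[z^{-1},qz]],\qquad
P^0=-\frac12+\sum_{n\ne0}\frac{z^n}{q^n-1}\in\C[[z,qz^{-1}]].
\]
Consequently $g\mapsto g^\infty(z)$ and $g\mapsto g^0(qz)$ are $S$-algebra homomorphisms $\mathcal A\to\C[[z^{-1},qz]]$. Both commute with $z\frac d{dz}$, and $P^\infty(z)-P^0(qz)=1$. It follows that for $g=p_k$ and $n\in\Z$,
\begin{equation}\label{eq:ell}
g_n^\infty=q^ng_n^0,\qquad (Pg)^\infty_n-q^n(Pg)^0_n=g_n^\infty.
\end{equation}

For a grading-preserving operator $A$ on $M^j$, write $T_j(A)=\sum_{m\ge0}q^m\tr_{M^j(m)}A$. Fix $D\in\Der(V)$ and operators $D_j$ as in Lemma \ref{lem:lift}. Define $S$-linear maps $V\ot S\to S$ by
\[
Z_j(b)=T_j(b_0),\qquad Z_j^D(b)=T_j(D_jb_0)\qquad(b\in V).
\]

\begin{prp}\label{prp:trace}
For $a,b\in V$, $k\in\N$ and $1\le j\le s$,
\[
Z_j(a[p_k]b)=0,\qquad Z_j^D(a[p_k]b)=Z_j\big((Da)[Pp_k]b\big).
\]
\end{prp}

\begin{proof}
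Let $K$ be a grading-preserving operator on $M^j$. Cyclicity of the trace gives
\[
T_j(Kb_{-n}a_n)=q^n\,T_j(a_nKb_{-n}).
\]
Hence Lemma \ref{lem:jac} yields, for $g\in\mathcal A$,
\begin{equation}\label{eq:TK}
T_j\big(K(a[g]b)_0\big)=\sum_{n\in\Z}(g_n^\infty-q^ng_n^0)\,T_j(Ka_nb_{-n})
+\sum_{n\in\Z}q^ng_n^0\,T_j([K,a_n]b_{-n}).
\end{equation}
These sums converge $q$-adically. Indeed $g_n^\infty$ and $q^ng_n^0$ lie in $S$ and are divisible by $q^n$ for $n>0$, while the traces are divisible by $q^{-n}$ for $n<0$.

Take $K=1$ and $g=p_k$ in \eqref{eq:TK}. By \eqref{eq:ell} we get the first identity. Taking $K=D_j$ and $g=p_k$ gives
\[
Z_j^D(a[p_k]b)=\sum_{n\in\Z}(p_k)_n^\infty\,T_j\big((Da)_nb_{-n}\big).
\]
Finally take $K=1$ and $g=Pp_k$, with $Da$ in place of $a$. By \eqref{eq:ell} the result is the same sum, and it equals $Z_j((Da)[Pp_k]b)$.
\end{proof}

Let $C=\bigoplus_{k\in\N}V\ot V$, and write $(a\ot b)_k$ for an element of the $k$-th summand. For a commutative $R$-algebra $B$, define a $B$-linear map
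\[
d_B:C\ot B\to V\ot B,\qquad (a\ot b)_k\mapsto a[p_k]b,
\]
and let $N_B$ be its cokernel. Thus $N_B=N_R\ot_RB$.

\begin{prp}\label{prp:free}
Assume that $V$ is $C_2$-cofinite. Then $Z=(Z_1,\dots,Z_s):V\ot S\to S^s$ is surjective, and its kernel is $\im d_S$.
\end{prp}

\begin{proof}
By Proposition \ref{prp:trace}, $Z$ factors through $N_S$. We have $p_1\in-x^{-2}+R[[x]]$. So for homogeneous $a,b$, the vector $a[p_1]b+a_{(-2)}b$ is an $R$-linear combination of vectors of weight less than $\wt(a_{(-2)}b)$. By induction on the weight, a graded complement of $C_2(V)$ generates $N_S$. Hence $N_S$ is a finitely generated $S$-module.

The space $N_S/qN_S$ is the quotient of $V$ by the span of the vectors $a[g]b$ with $g\in\C\oplus\cR_{1,1}$. This span contains $O_0(V)$ by \eqref{eq:On}. Moreover $(a[1]b)_0=[a_0,b_0]$ by Lemma \ref{lem:jac}. By Theorem \ref{thm:An}, $N_S/qN_S$ is therefore a quotient of the space of $\bigoplus_j\End M^j(0)$ modulo commutators. Its dimension is at most $s$, and Nakayama's lemma shows that $N_S$ is generated by $s$ elements.

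Modulo $q$, the map $Z$ sends $b$ to $(\tr_{M^j(0)}b_0)_j$, and this map is onto $\C^s$. So $Z:N_S\to S^s$ is surjective, again by Nakayama's lemma. A surjection onto $S^s$ from a module with $s$ generators is an isomorphism.
\end{proof}

\section{Proof of Theorem \ref{main}}
Throughout this section $V$ satisfies the hypotheses of Theorem \ref{main}.

\subsection{Deformations of the vacuum functional}
We first formalize what it means for $\chi$ to survive the deformation \eqref{intro}.

\begin{dfn}
A \emph{potential} for $D\in\Der(V)$ is a functional $\psi\in V^*$ such that
\begin{equation}\label{eq:pot}
\psi(a[g]b)=\chi\big((Da)[xg]b\big)\qquad(a,b\in V,\ g\in\cR_{1,1}).
\end{equation}
\end{dfn}

By \eqref{eq:chi}, this says exactly that the $\DD$-linear map $\chi-\delta\psi:V\ot\DD\to\DD$ satisfies
\begin{equation}\label{eq:pot2}
(\chi-\delta\psi)\circ\fL_{1,1}=0.
\end{equation}
Taking $b=\one$ and $g=\rho$ in \eqref{eq:pot} gives $\psi(\p a)=\chi(Da)=0$. So every potential satisfies
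\begin{equation}\label{eq:potd}
\psi\circ\p=0.
\end{equation}

\begin{lem}\label{lem:inner}
For $J\in V_1$, the functional $\psi_J=\chi\circ J[x]$ is a potential for $J_{(0)}$, and
\[
\psi_J(L(-1)b)=-\chi(b_1J)\qquad(b\in V).
\]
\end{lem}

\begin{proof}
We have $J_{[0]}=J_{(0)}$, so \eqref{eq:comm} gives
\[
J[x]\,a[g]=a[g]\,J[x]+(J_{(0)}a)[xg]+(J_{[1]}a)[g].
\]
Applying $\chi$ and \eqref{eq:chi} proves the first claim. Next, $J[x]=\Res_y\log(1+y)\,Y(J,y)$, and hence $[J[x],L(-1)]=J[z^{-1}]$. Thus $\psi_J(L(-1)b)=\chi(J[z^{-1}]b)$. By Lemma \ref{lem:jac},
\[
(J[z^{-1}]b)_0\one=J_{-1}b_1\one-b_1J_{-1}\one=-b_1J .\qedhere
\]
\end{proof}

\begin{lem}\label{lem:zero}
If $D\in\Der(V)$ has a potential $\psi$ with $\psi\circ L(-1)=0$, then $D=0$.
\end{lem}

\begin{proof}
By \eqref{eq:potd} we have $\psi\circ L(0)=0$, so $\psi$ is a multiple of $\chi$. Then \eqref{eq:chi} and \eqref{eq:pot} give $\chi((Da)[x\rho]b)=0$ for all $a,b\in V$.

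Let $a\in V_n$ and $b\in V_m$. Comparing weights shows that $\chi(Y(Da,y)b)=c\,y^{-n-m}$ for some $c\in\C$. By \eqref{eq:ag},
\[
0=c\,\Res_y\frac{(1+y)^n\log(1+y)}{y^{n+m+2}}
=c\,\frac{d}{dt}\binom{t}{n+m+1}\bigg|_{t=n}
=c\,\frac{(-1)^m\,n!\,m!}{(n+m+1)!}.
\]
Hence $c=0$. So the image of $D$ lies in
\[
I=\{v\in V\mid \chi(Y(v,y)b)=0\text{ for all }b\in V\}.
\]
For $a,v,b\in V$, the series $\chi(Y(v,y_2)Y(a,y_1)b)$ and $\chi(Y(Y(a,y_1-y_2)v,y_2)b)$ are expansions of the same rational function \cite{LL}. If $v\in I$, the first vanishes, and so does the second. Thus $I$ is a submodule of $V$. It does not contain $\one$, and $V$ is simple. Therefore $I=0$.
\end{proof}

The next proposition is the main step.

\begin{prp}\label{prp:exist}
Every derivation of $V$ has a potential.
\end{prp}

\begin{proof}
Let $D\in\Der(V)$, and put $F=\C(E_4,E_6)\subset K=\C((q))$. Define $R$-linear maps $\alpha,\beta:C\ot R\to V\ot R$ by
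\[
\alpha\big((a\ot b)_k\big)=(Da)[\zeta p_k]b,\qquad \beta\big((a\ot b)_k\big)=(Da)[xp_k]b .
\]
Extend $\alpha,\beta,Z_j,Z_j^D$ linearly over $K$. By Proposition \ref{prp:trace} and \eqref{eq:Pzeta},
\begin{equation}\label{eq:key}
Z_j^D(d_Kc)=Z_j\big(\alpha c+\tfrac1{12}E_2\,\beta c\big)\qquad(c\in C\ot K,\ 1\le j\le s).
\end{equation}
By Proposition \ref{prp:free}, $Z$ induces an isomorphism $N_K\to K^s$.

Let $c\in\ker d_F$. Then $\alpha c$ and $\beta c$ lie in $V\ot F$; denote their classes in $N_F$ by $\bar\alpha$ and $\bar\beta$. The left side of \eqref{eq:key} is zero for every $j$. Hence
\[
\bar\alpha\ot1+\tfrac1{12}\,\bar\beta\ot E_2=0\qquad\text{in }N_F\ot_FK=N_K.
\]
The elements $1$ and $E_2$ of $K$ are linearly independent over $F$, so $\bar\beta=0$. In particular $Z_1(\beta c)=0$. Since $\ker d_K=(\ker d_F)\ot_FK$, the map $Z_1\circ\beta$ vanishes on $\ker d_K$, and hence on $\ker d_S$.

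There is therefore a well-defined $S$-linear map
\[
\Psi:\im d_S\to S,\qquad \Psi(d_Sc)=Z_1(\beta c).
\]
By Proposition \ref{prp:free} the quotient $(V\ot S)/\im d_S$ is free. So $\im d_S$ is a direct summand, and $\Psi$ extends to an $S$-linear map $V\ot S\to S$. By construction,
\[
\Psi(a[p_k]b)=Z_1\big((Da)[xp_k]b\big)\qquad(a,b\in V,\ k\in\N).
\]
Now set $q=0$. Then $Z_1$ becomes $\chi$, and $\Psi$ becomes a functional $\psi\in V^*$. The specializations of the $p_k$ span $\C\oplus\cR_{1,1}$, so $\psi$ satisfies \eqref{eq:pot}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We first prove that every $D\in\Der(V)$ is inner.

Let $W$ be the vertex operator algebra of the $E_8$ root lattice. It is rational, $C_2$-cofinite and of CFT type, and these properties pass to tensor products (see \cite{DMZ,DLM1,DLM4}). Suppose that the derivation $D\ot1$ of $V\ot W$ is the zero mode of $J\ot\one+\one\ot J'$. Restricting to $V\ot\one$ then gives $D=J_{(0)}$. So we may replace $V$ by $V\ot W$. A vector of norm one in the Cartan subalgebra of $W_1$ now provides the element $u$ required in Proposition \ref{prp:PW}.

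By Proposition \ref{prp:exist}, $D$ has a potential $\psi$. Put
\[
\Phi=\chi-\delta\psi,\qquad \eta=\psi\circ L(-1),
\]
so that $\Phi\circ L(-1)=-\delta\eta$. Let $a\in V$ and $g\in\cR_{2,1}$. By Proposition \ref{prp:rel}(3), both $a\{g\}$ and $[L(-1),a\{g\}]$ lie in $\fL_{1,1}$. Hence \eqref{eq:pot2} gives $\Phi\circ L(-1)\circ a\{g\}=0$, that is, $\eta\circ a[g]=0$. Moreover $L(-1)(\p+1)=\p L(-1)$, so $\eta\circ(\p+1)=0$ by \eqref{eq:potd}. Proposition \ref{prp:PW} yields $J\in V_1$ with
\begin{equation}\label{eq:J}
\eta(e[\gamma]b)=-\chi(b_1J)\qquad(b\in V).
\end{equation}

Since $\chi\circ e[\gamma]=\chi$, we can write
\[
\Phi\circ e\{\gamma\}=\chi-\delta\tilde\psi\qquad\text{with }\tilde\psi\in V^*.
\]
Here $e\{\gamma\}\in\fL_{2,0}$, and $[\fL_{2,0},\fL_{1,1}]\subset\fL_{1,1}$. Thus $\tilde\psi$ satisfies \eqref{eq:pot2} and is again a potential for $D$. We also have $[e\{\gamma\},L(-1)]\in\fL_{1,1}$, whence
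\[
-\delta\,\tilde\psi\circ L(-1)=\Phi\circ e\{\gamma\}\circ L(-1)=\Phi\circ L(-1)\circ e\{\gamma\}=-\delta\,\eta\circ e[\gamma].
\]
By \eqref{eq:J} and Lemma \ref{lem:inner}, this means that $\tilde\psi\circ L(-1)=\psi_J\circ L(-1)$. So $\tilde\psi-\psi_J$ is a potential for $D-J_{(0)}$ which vanishes on $L(-1)V$. Lemma \ref{lem:zero} gives $D=J_{(0)}$.

It remains to prove injectivity, for which we return to the original algebra $V$. Let $J\in V_1$ with $J_{(0)}=0$. By Lemma \ref{lem:inner}, $\psi_J\circ a[g]=0$ for all $a\in V$ and $g\in\cR_{1,1}$. In particular $\psi_J$ vanishes on $O_0(V)$. By Theorem \ref{thm:An} and \eqref{eq:gamma}, $\psi_J\circ e[\gamma]$ is a multiple of $\chi$. By \eqref{eq:comm} and \eqref{eq:filt}, $[e[\gamma],L(-1)]$ is a sum of operators $a[g]$ with $g\in\cR_{1,1}$. Hence for all $b\in V$,
\[
0=\psi_J\big(e[\gamma]L(-1)b\big)=\psi_J\big(L(-1)e[\gamma]b\big)=-\chi\big((e[\gamma]b)_1J\big)=-\chi(b_1J).
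\]
The vectors $b_nJ$, with $b\in V$ and $n\in\Z$, span a graded submodule of $V$ \cite{LL}. We have just shown that its weight zero part is zero. Since $V$ is simple, this submodule is zero, and so $J=0$. Theorem \ref{main} is proved. \qed

\end{document}
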